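\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{question}[thm]{Question}
\newtheorem{example}[thm]{Example}
\newtheorem{claim}[thm]{Claim}
\newtheorem{properties}[thm]{Properties}
\numberwithin{equation}{thm}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\bM}{\overline{M}_h}
\newcommand{\bsM}{\overline{\mathcal M}_h}
\newcommand{\lap}{\partial_t\partial_{\bar t}}
\newcommand{\bs}{{\bf s}}
\begin{document}
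\title[Complete hyperbolicity of moduli spaces]{On the complete
hyperbolicity of moduli spaces for canonically polarized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a polynomial $h$ of degree $n\geq 1$. We write $\sM_h$ for the moduli
stack of canonically polarized complex manifolds with Hilbert polynomial
$h$, and $M_h$ for its coarse moduli scheme \cite{Vie}, with the reduced
structure. E. Viehweg and K. Zuo proved in \cite{V-Z} that a variety $U$
contains no entire curve if it carries a family in $\sM_h(U)$ with a
quasi-finite moduli map. For $n=1$ much more is known. By H. Royden
\cite{Roy} the Kobayashi distance of the Teichm\"uller space is the
Teichm\"uller distance, so a curve cannot degenerate within a finite
distance. In this article we show that the same holds for surfaces, and
that in any dimension only log terminal degenerations can occur at a
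finite distance.

\begin{theorem}\label{main}
Let $n\leq 2$. Let $U$ be a quasi-projective variety carrying a family in
$\sM_h(U)$ whose moduli map $\varphi:U\to M_h$ is finite. Then $U$ is
complete hyperbolic, i.e. its Kobayashi pseudo-distance $d_U$ is a complete
distance.
\end{theorem}

Here $U$ may be singular, and nothing is assumed about the Kodaira-Spencer
map or the period map. In particular \ref{main} applies to the finite
coverings of $M_h$ constructed by J. Koll\'ar and C. S. Seshadri
(\cite{Vie}, 9.25). One cannot replace ``finite'' by ``quasi-finite'', since
removing a smooth point from $U$ destroys completeness if $\dim U\geq 2$.

To state the result for all $n$, let $\bM$ be the projective
compactification of $M_h$ by stable varieties. A {\it moduli disc} is a map
$\gamma:\Delta\to M_h$ from the unit disc which is induced by a smooth
family over $\Delta$. For $x,y\in M_h$ let $d(x,y)\in[0,\infty]$ be the
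infimum of the Poincar\'e lengths of all chains of moduli discs joining $x$
and $y$. This is the Kobayashi pseudo-distance of the stack $\sM_h$, and
every moduli map $(U,d_U)\to (M_h,d)$ is distance decreasing.

\begin{theorem}\label{general}
For all $n\geq 1$ one has:
\begin{enumerate}
\item[a)] $d$ is a distance, and it defines the usual topology on $M_h$.
Every variety $U$ with a quasi-finite moduli map to $M_h$ is Kobayashi
hyperbolic.
\item[b)] The closure in $\bM$ of a $d$-bounded set contains only normal
varieties with log terminal singularities.
\item[c)] Every Cauchy sequence for $d$ converges in $\bM$. The limit
variety has no isolated singular point whose index one covering is a
complete intersection.
\item[d)] For $n\leq 2$ the distance $d$ is complete. For $n=3$ the limit of
a Cauchy sequence is either smooth or not terminal.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{extension}
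Let $T$ be a closed analytic subset of codimension at least two in a complex
manifold $S$. The moduli map of a family in $\sM_h(S\setminus T)$ extends to
a holomorphic map $S\to\bM$, all of whose values are log terminal varieties.
For $n\leq 2$ the values lie in $M_h$.
\end{corollary}

The theorem of Viehweg and Zuo has been extended in several directions.
M. Popa, B. Taji and L. Wu \cite{PTW} obtained Brody hyperbolicity for
minimal manifolds of general type. Y. Deng \cite{Den} obtained it, together
with pseudo Kobayashi hyperbolicity, for polarized manifolds with a
semi-ample canonical sheaf, and the big Picard theorem is shown in
\cite{DLSZ}. W.-K. To and S.-K. Yeung \cite{T-Y} proved that a manifold $U$
is Kobayashi hyperbolic if the Kodaira-Spencer map is injective at every
point (see also \cite{Sch}, \cite{BPW} and \cite{Den}). These results do not
give completeness. For curves the metric of To and Yeung is the
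Weil-Petersson metric, which is incomplete.

The main content of \ref{general} lies in b), c) and d). Part b) resembles
the description of Calabi-Yau degenerations at finite Weil-Petersson
distance, due to C.-L. Wang \cite{Wan}, V. Tosatti \cite{Tos} and
S. Takayama \cite{Tak}. For curves, \ref{extension} is a form of the purity
theorem of L. Moret-Bailly \cite{MB}.

Our main tool is a pointwise Arakelov inequality. Semi-positive metrics on
pluricanonical direct images are known from \cite{B-P}. We need one metric
whose curvature is bounded from both sides.

\begin{theorem}\label{metric}
Let $\nu\geq 2$. For canonically polarized manifolds $F$ of dimension $n$
with $\omega_F^\nu$ globally generated there is a natural norm on the line
$\det H^0(F,\omega_F^\nu)$, varying continuously in families, with the
following property. If $f:X\to\Delta$ is a smooth family of such manifolds,
$N$ the rank of $f_*\omega^\nu_{X/\Delta}$ and $\eta$ a generator of its
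determinant, then in the sense of distributions
$$
0\ \leq\ -\lap\log|\eta|^2\ \leq\ \frac{N\nu\, n(n+1)}{(1-|t|^2)^2}.
$$
\end{theorem}

For $n\geq 4$ a classical construction shows that one cannot replace ``log
terminal'' by ``smooth'' in \ref{general}, b) (see \ref{example}). We were
not able to decide the one remaining dimension.

\begin{question}
Is $d$ complete for $n=3$?
\end{question}

The plan of the proof is explained at the end of section 1.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to two estimates}

\begin{notations}\label{not1}
We use the following facts on stable varieties, for which we refer to
\cite{Kol2} and, for the ampleness, to \cite{Kol1} and \cite{Fuj}. The
reduced closure $\bsM$ of $\sM_h$ in the stack of stable varieties is a
proper Deligne-Mumford stack with coarse space $\bM$. For the universal
family $f:\sX\to\bsM$ all reflexive powers $\omega^{[m]}$ of the relative
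dualizing sheaf are flat and compatible with base change. We fix a
sufficiently divisible $\nu\geq 2$. Then $\omega^{[\nu]}$ is invertible, and
it is very ample and without higher cohomology on each fibre. Moreover, for
$\lambda=\det f_*\omega^{[\nu]}$ there are sections
$\sigma_0,\ldots,\sigma_\ell$ of some power $\lambda^k$ which define an
embedding $\bM\subset\P^\ell$.

A point $[F]\in\bM$ has an analytic neighborhood $W/G$, where $G$ is a finite
group and where $W$ carries a stable family with fibre $F$ over a $G$-fixed
point $w_0$. We call $W$ a chart at $[F]$.

We write $\rho(t)=(1-|t|^2)^{-2}$. For a moduli disc $\gamma$ choose a
generator $\eta$ of the pullback of $\lambda$, and put
$$
\sigma_i=c_i(t)\,\eta^k\quad\mbox{and}\quad
u_\gamma=\log\sum_{i=0}^\ell|c_i|^2 .
$$
So $\lap u_\gamma\,|dt|^2$ is the pullback of the Fubini-Study metric. The
letter $C$ stands for constants, which may change from line to line but never
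depend on $\gamma$.
\end{notations}

Theorems \ref{main} and \ref{general} will follow from the next two
propositions.

\begin{proposition}\label{lip}
There is a constant $C$ with $\lap u_\gamma\leq C\rho$ for all moduli discs
$\gamma$.
\end{proposition}

\begin{proposition}\label{height}
There are a continuous function $\beta:M_h\to[1,\infty)$ and a constant $C$
such that:
\begin{enumerate}
\item[i)] $-C\rho\leq\lap(\beta\circ\gamma)\leq C\rho$ for all moduli discs
$\gamma$, in the sense of distributions.
\item[ii)] $\beta(x_j)\to\infty$ whenever $x_j\in M_h$ converges in $\bM$ to
a variety which is not normal or not log terminal.
\end{enumerate}
\end{proposition}

The reduction needs two lemmas.

\begin{lemma}\label{harnack}
Let $b\geq 1$ be a continuous function on the disc $|t|<r$ with
$|\lap b|\leq A$. Then $b$ is of class $C^1$, and $|d\log b(0)|$ is bounded
by a constant depending only on $A$ and $r$.
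\end{lemma}

\begin{proof}
The logarithmic potential $p$ of the bounded function $\lap b$ is of class
$C^1$. It satisfies $\lap p=\lap b$, and $|p|$ and $|dp|$ are bounded by some
$A'=A'(A,r)$. The function $b-p+A'$ is positive and harmonic, so Harnack's
inequality gives
$$
|db(0)|\leq A'+\frac{2}{r}\,(b(0)+2A').
$$
Now divide by $b(0)\geq 1$.
\end{proof}

\begin{lemma}\label{equation}
Assume that $[F]\in\bM$ has an isolated singular point $p$ whose index one
covering is a complete intersection, possibly smooth. Then in a neighborhood
of $[F]$ there is a holomorphic function $g$ which vanishes at $[F]$ and has
no zero on $M_h$.
\end{lemma}

\begin{proof}
Let $X\to W$ be the family over a chart, and let $r$ be the index of $F$ at
$p$. By base change $\omega^{[r]}_{X/W}$ is trivial near $p$. A
trivialization defines a $\Z/r$-covering
$$
X'={\rm Spec}\bigoplus_{m=0}^{r-1}\omega^{[m]}_{X/W}
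$$
of a neighborhood of $p$. It is flat over $W$, and its fibre over $w_0$ is
the index one covering $(F',p')$. Over the smooth points of the fibres $X_w$
the covering is \'etale and the group acts freely.

Suppose that $F'$ is smooth. Then $r>1$ and $X'\to W$ is smooth at $p'$. The
action is linear in suitable relative coordinates, so it has a fixed point in
every nearby fibre. Hence all nearby $X_w$ are singular, contradicting the
density of $M_h$.

So $(F',p')$ is an isolated complete intersection singularity. The germ of
$X'\to W$ is induced from its miniversal deformation. The critical locus of
the latter is finite over the base, and its image is a hypersurface through
the origin (\cite{Loo}, chapters 4 and 6). Let $g_0$ be the pullback to $W$
of an equation of this hypersurface. Then $g_0(w_0)=0$. After shrinking $W$,
the condition $g_0(w)=0$ implies that $X'_w$ is singular, hence that $X_w$ is
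singular. We take for $g$ the product of the $G$-translates of $g_0$.
\end{proof}

\begin{proof}[Proof of \ref{general}, \ref{main} and \ref{extension}]
A chain of moduli discs defines a path in $M_h$, made up of images of
geodesic segments. Integrating \ref{lip} along such paths we obtain
$$
d_{\rm FS}(x,y)\leq C\,d(x,y)
$$
for the Fubini-Study distance. On the other hand $d$ is continuous, since on
a chart it is dominated by the continuous pseudo-distance $d_W$. So $d$ is a
distance defining the usual topology, and Cauchy sequences converge in $\bM$.

Let $\varphi:U\to M_h$ be a quasi-finite moduli map and let $y\neq y'$ be
points of $U$. Choose a relatively compact neighborhood $V$ of $y$ with
$y'\notin V$ and $\varphi(y)\notin\varphi(\partial V)$. Every path from $y$
to $y'$ meets $\partial V$, hence
$d_U(y,y')\geq d(\varphi(y),\varphi(\partial V))>0$. This proves a).

By \ref{height}, i), and \ref{harnack} the derivative of
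$\log\beta\circ\gamma$ at $0$ is bounded independently of $\gamma$. Composing
$\gamma$ with automorphisms of $\Delta$ we obtain the same bound at all
points, with respect to the Poincar\'e metric. Therefore
$$
|\log\beta(x)-\log\beta(y)|\leq C\,d(x,y),
$$
and b) follows from \ref{height}, ii).

Let $x_j$ be a Cauchy sequence with limit $x=[F]$, and suppose that $F$ has a
singular point as in \ref{equation}. Let $B_\epsilon$ be the Fubini-Study
ball of radius $\epsilon$ around $x$. Choose $\epsilon$ such that $g$ is
defined on $B_{2\epsilon}$ and $-\log|g|\geq 1$ there. By \ref{lip} there is
some $r>0$ such that every moduli disc with $\gamma(0)\in B_\epsilon$ maps
$\{|t|<r\}$ to $B_{2\epsilon}$. On this disc $-\log|g\circ\gamma|$ is
harmonic. By \ref{harnack} the function $\log(-\log|g|)$ has a uniformly
bounded derivative along moduli discs, at all points of
$B_\epsilon\cap M_h$. For large $i$ and $j$ the points $x_i$ and $x_j$ are
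joined by chains so short that their paths stay in $B_\epsilon$. Hence
$\log(-\log|g(x_j)|)$ is bounded, contradicting $g(x)=0$. This proves c).

Normal curves are smooth. Log terminal surface singularities and terminal
threefold singularities are isolated, and their index one coverings are
hypersurfaces (\cite{K-M}, chapters 4 and 5). So d) follows from a), b)
and c).

In \ref{main}, the image of a Cauchy sequence in $U$ converges in $M_h$ by
d). Since $\varphi$ is proper, the sequence has an accumulation point in $U$,
and since $d_U$ is continuous, it converges.

In \ref{extension} we may assume that $S$ is a polydisc. Then
$d_{S\setminus T}$ is the restriction of $d_S$ (see \cite{C-O}). So the
moduli map is Lipschitz from $d_S$ to $d_{\rm FS}$, and it extends
continuously, hence holomorphically. Its values are limits of Cauchy
sequences, and b) and d) apply.
\end{proof}

\begin{example}\label{example}
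Following D. Mumford \cite{Mum}, one obtains discriminants of high
codimension from Grassmannians with a small dual variety. The dual of
${\rm Gr}(2,5)\subset\P^9$ has codimension three, so it misses the plane
spanned by three general linear forms $l_1,l_2,l_3$. Let $K\subset\P^{10}$ be
the projective cone over ${\rm Gr}(2,5)$, with additional coordinate $x_0$.
For $y\in\C^3$ put
$$
K_y=K\cap\{l_i=y_ix_0;\ i=1,2,3\}.
$$
These are Gorenstein fourfolds with canonical sheaf $\sO(-3)$. They are
smooth for $y\neq 0$, whereas $K_0$ is the cone over a smooth Fano threefold
of index two and has a log terminal singularity at the vertex.

Take double coverings, ramified along a general hypersurface of degree $8$.
Over a small ball they form a stable family whose only singular fibre lies
over $0$. A sequence tending to $0$ is a Cauchy sequence in the punctured
ball, so $d$ is not complete. Products with a fixed manifold give the same
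conclusion for suitable $h$ of any degree $n\geq 4$.
\end{example}

The rest of the article is organized as follows. In section 2 we consider
the cyclic coverings of \cite{V-Z} for all pluricanonical forms at once. The
additional parameters provide a direction in which the tautological $n$-form
has no covariant derivative. In section 3 this direction is used in a maximum
principle, which bounds the Higgs field although the coverings degenerate.
Theorem \ref{metric} is obtained in section 4 by integrating over the
pluricanonical system. In section 5 we study integrals of pluricanonical
forms near the boundary of $M_h$, and we prove \ref{lip} and \ref{height}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cyclic coverings and their Higgs bundles}

\begin{notations}\label{not2}
In sections 2, 3 and 4 we consider any smooth family $f:X\to\Delta$ of
canonically polarized manifolds of dimension $n$, and any $\nu\geq 2$ for
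which $\omega^\nu=\omega^\nu_{X/\Delta}$ is globally generated on all fibres.
By Kodaira's vanishing theorem $f_*\omega^\nu$ is locally free and compatible
with base change. Choosing a basis, we identify its total space with
$\Delta\times\C^N$. The function
$$
\psi(t,s)=\nu\log\int_{X_t}|s|^{2/\nu}
$$
is continuous for $s\neq 0$, and $\psi(t,as)=\psi(t,s)+\log|a|^2$.

Let $\sU\subset\Delta\times\C^N$ be the set of all $x=(t,s)$ for which
$s\neq 0$ has a smooth zero divisor. Its complement is a closed analytic
subset, which contains no fibre $\{t\}\times\C^N$. For $x\in\sU$ the equation
$z^\nu=s$ in the total space of $\omega_{X_t}$ defines a smooth cyclic
covering $\pi:Z_x\to X_t$. These coverings form a smooth family $Z\to\sU$,
polarized by $\pi^*\omega$. The tautological section $z$ of $\pi^*\omega$
gives a holomorphic $n$-form $e=s^{1/\nu}$ on $Z_x$.

Consider the eigenspace of $\Z/\nu$ in the primitive cohomology of degree $n$
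which contains $e$. It is a polarized complex variation of Hodge structures
on $\sU$. We denote its Gau\ss-Manin connection by $\nabla$, its Higgs bundle
by $(\bigoplus E^{p,q},\theta)$, the Hodge norm by $\|\cdot\|$ and the Chern
connection on $E^{p,q}$ by $D$. Then $e$ is a holomorphic section of
$E^{n,0}$, and
$$
\psi=\nu\log\|e\|^2+{\rm const}.
$$
For a tangent vector $w$ of type $(1,0)$ let $L_w$ denote the Levi form,
evaluated at $w$. Griffiths' curvature formula (\cite{Gri}, chapter II) says
that for a holomorphic section $\alpha$ of $E^{p,q}$ one has, outside of its
zeros,
\begin{equation}\label{griffiths}
L_w\log\|\alpha\|^2=
\frac{\|(D_w\alpha)^\perp\|^2+\|\theta_w^*\alpha\|^2-\|\theta_w\alpha\|^2}
{\|\alpha\|^2}.
\end{equation}
Here $\theta_w^*$ is the adjoint of $\theta_w$, and $\perp$ denotes the
component orthogonal to $\alpha$.
\end{notations}

The first part of the next lemma is the comparison of Higgs bundles from
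\cite{V-Z}, section 6.

\begin{lemma}\label{higgs}
There are holomorphic sections $e_j$ of $E^{n-j,j}$, with $e_0=e$ and
$e_{n+1}=0$, such that:
\begin{enumerate}
\item[i)] $\theta_we_j=dt(w)\,e_{j+1}$ for all tangent vectors $w$ of $\sU$.
\item[ii)] For $r<1$ the functions $q_j=\|e_j\|^2/\|e\|^2$ are bounded on
$\sU\cap\{|t|\leq r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pulling back forms and multiplying with $z$ defines morphisms
$$
\pi^*(\Omega^p_{X\times_\Delta\sU}\otimes\omega^{-1})\longrightarrow
\Omega^p_Z,
$$
compatible with the filtrations given by forms from $\sU$. So the induced
maps
$$
H^j(X_t,\Omega^{n-j}_{X_t}\otimes\omega_{X_t}^{-1})\longrightarrow
H^j(Z_x,\Omega_{Z_x}^{n-j})
$$
commute with the edge morphisms of these filtrations. On the right hand side
the edge morphism in the direction $w$ is $\theta_w$. On the left hand side
it is the contraction with the Kodaira-Spencer class of $X\times_\Delta\sU$.
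This class is $dt(w)[\mu_t]$, where $[\mu_t]\in H^1(X_t,T_{X_t})$ is the
Kodaira-Spencer class of $f$. Since $e$ is the image of $1$, the sections
$e_j=\theta_{\partial_t}^je$ satisfy i).

For ii) choose a K\"ahler form $\kappa$ in $c_1(\omega_{X_t})$ and a
Dolbeault representative $\mu_t$, both depending smoothly on $t$. Contracting
$1$ with $\mu_t$ a number of $j$ times gives an $(n-j,j)$-form $\alpha_j$
with values in $\omega^{-1}$. One has $|\alpha_j|_\kappa\leq A$ for
$|t|\leq r$, with $A$ independent of $s$. The class $e_j$ is represented, up
to sign, by $z\,\pi^*\alpha_j$.

Let $\kappa'$ be a K\"ahler form on $Z_x$ in the class of $\pi^*\kappa$, and
put $\kappa_\epsilon=\pi^*\kappa+\epsilon\kappa'$. As $e_j$ is primitive of
degree $n$, its Hodge norm is the $L^2$ norm of its
$\kappa_\epsilon$-harmonic representative. This is at most the $L^2$ norm of
any other Dolbeault representative. Since $\kappa_\epsilon\geq\pi^*\kappa$,
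we find
$$
\|e_j\|^2\leq A^2\int_{Z_x}|z|_\kappa^2\,\frac{\kappa_\epsilon^n}{n!}.
$$
For $\epsilon\to 0$ the integral tends to $\|e\|^2$.
\end{proof}

\begin{lemma}\label{horizontal}
At each point of $\sU$ there is a tangent vector $\zeta$ with $dt(\zeta)=1$
and $D_\zeta e=0$.
\end{lemma}

\begin{proof}
A tangent vector with $dt(v)=0$ is an element $v\in H^0(X_t,\omega^\nu)$. It
suffices to show that $v\mapsto D_ve$ is surjective onto $E^{n,0}_x$.

Given $\alpha\in E^{n,0}_x$, the meromorphic function $\alpha/e$ is
invariant. So $v=\nu s\alpha/e$ is a meromorphic section of
$\omega_{X_t}^\nu$. Since $\alpha$ is square integrable, the function
$|v|^2|s|^{2/\nu-2}$ is locally integrable. Hence $v$ is locally square
integrable, and therefore holomorphic.

By \ref{higgs}, i), one has $\theta_ve=0$, so $D_ve=\nabla_ve$. On the
complement of the ramification divisor, the derivative of
$(s+\tau v)^{1/\nu}$ at $\tau=0$ is $ve/(\nu s)=\alpha$. Thus the holomorphic
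forms $D_ve$ and $\alpha$ have the same periods over all cycles in this
complement. Their difference lies in the image of the Gysin map of the smooth
ramification divisor. This image contains no non-zero class of type $(n,0)$,
so $D_ve=\alpha$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curvature estimates}

Combining all iterated Kodaira-Spencer classes with suitable weights is an
idea used in \cite{Sch}, \cite{T-Y}, \cite{BPW} and \cite{Den}. We apply it
on $\sU$, taking the supremum over $t$ and $s$ simultaneously.

\begin{proposition}\label{schwarz}
On $\sU$ one has $q_1\leq n(n+1)\rho$, and
\begin{equation}\label{levi}
L_w\psi=\nu\,\frac{\|(D_we)^\perp\|^2}{\|e\|^2}-\nu\,q_1\,|dt(w)|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Since $\theta^*_we=0$, the formula follows from (\ref{griffiths}) and
\ref{higgs}, i). In particular $L_\zeta\psi=-\nu q_1\leq 0$ for the vector
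$\zeta$ of \ref{horizontal}.

For $j\geq 1$ one has
$\langle\theta_\zeta^*e_j,e_{j-1}\rangle=\|e_j\|^2$, hence
$\|\theta_\zeta^*e_j\|\cdot\|e_{j-1}\|\geq\|e_j\|^2$. Wherever $e_j\neq 0$,
formula (\ref{griffiths}) therefore gives
\begin{equation}\label{toda}
L_\zeta\log q_j\ \geq\ L_\zeta\log\|e_j\|^2\ \geq\
\frac{q_j}{q_{j-1}}-\frac{q_{j+1}}{q_j}.
\end{equation}

Fix $r<1$ and put $\rho_r=r^2(r^2-|t|^2)^{-2}$, so that
$\lap\log\rho_r=2\rho_r$. The numbers $a_j=(n+j)(n+1-j)$ satisfy
$$
a_1=n(n+1),\quad a_{n+1}=0\quad\mbox{and}\quad a_j-a_{j+1}=2j.
$$
By \ref{higgs}, ii), there is a smallest $M\geq 0$ with
\begin{equation}\label{defM}
q_j\leq a_1\cdots a_j\,(M\rho_r)^j\quad\mbox{on }\sU\cap\{|t|<r\},
\mbox{ for } j=1,\ldots,n.
\end{equation}
This inequality holds trivially for $j=0$ and $j=n+1$. It suffices to show
that $M\leq 1$, and then to let $r$ tend to $1$. Assume that $M>0$, and
choose $j$ such that
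$$
\Phi=\log q_j-\log\big(a_1\cdots a_j(M\rho_r)^j\big)
$$
has supremum $0$.

\begin{claim}\label{maximum}
There is a sequence of points in $\sU\cap\{|t|<r\}$ along which $\Phi\to 0$
and $L_\zeta\Phi\leq 0$.
\end{claim}

\begin{proof}
The complement of $\sU$ defines a proper closed analytic subset of
$\Delta\times\P^{N-1}$. Over a neighborhood of $\{|t|\leq r\}$ it lies in the
zero set of a holomorphic function $P(t,s)\not\equiv 0$, homogeneous of some
degree $m\geq 0$ in $s$. The function
$$
p=\log|P|^2-m\psi
$$
is defined on $\{|t|\leq r\}\times\P^{N-1}$. It is bounded above, it tends to
$-\infty$ along $P=0$, and $L_\zeta p\geq 0$ where $P\neq 0$.

The function $\Phi$ is also invariant under scaling of $s$. It is at most
$0$, and by \ref{higgs}, ii), it tends uniformly to $-\infty$ for $|t|\to r$.
So for $\epsilon>0$ the function $\Phi+\epsilon p$ attains its maximum at a
point $x_\epsilon$ with $|t|<r$, $P\neq 0$ and $e_j\neq 0$. At this point
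$L_\zeta\Phi\leq-\epsilon L_\zeta p\leq 0$. For every $x$ with $P(x)\neq 0$
one has
$$
\Phi(x_\epsilon)\geq\Phi(x)+\epsilon\,(p(x)-\sup p).
$$
Such points are dense, so $\Phi(x_\epsilon)\to 0$ for $\epsilon\to 0$.
\end{proof}

Along the sequence in \ref{maximum} one has
$q_j=e^\Phi a_1\cdots a_j(M\rho_r)^j$, whereas $q_{j-1}$ and $q_{j+1}$ are
bounded by (\ref{defM}). From (\ref{toda}) we obtain
$$
0\geq L_\zeta\Phi\geq
\big(e^{\Phi}a_jM-e^{-\Phi}a_{j+1}M-2j\big)\rho_r .
$$
Dividing by $\rho_r$ and passing to the limit gives $2jM\leq 2j$.
\end{proof}

\begin{corollary}\label{psh}
The function
$$
\Psi(t,s)=\psi(t,s)-\nu n(n+1)\log(1-|t|^2)
$$
is plurisubharmonic on $\Delta\times(\C^N\setminus\{0\})$. In particular
$\Psi(t,s(t))$ is subharmonic for every non-zero holomorphic section $s(t)$
of $f_*\omega^\nu$.
\end{corollary}

\begin{proof}
Since $-\lap\log(1-|t|^2)=\rho$, the function is plurisubharmonic on $\sU$ by
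\ref{schwarz}. It is continuous, and the complement of $\sU$ is a nowhere
dense analytic set, so it is plurisubharmonic everywhere.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A metric on the determinant}

We pass from $\psi$ to the determinant by means of the Aubin-Mabuchi energy.
For smooth Finsler metrics this amounts to computing the first Chern form by
an integration over the projective bundle, as in \cite{Kob} and \cite{FLW}.

Let $V$ be a complex vector space of dimension $N$ and let $\P(V)$ be its
space of lines. A {\it weight} is a continuous plurisubharmonic function
$\psi$ on $V\setminus\{0\}$ with $\psi(as)=\psi(s)+\log|a|^2$. For
$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ the current $dd^c\psi$
descends to $\P(V)$. For two weights put
$$
{\mathcal E}(\psi,\psi')=\sum_{j=0}^{N-1}\int_{\P(V)}(\psi-\psi')\,
(dd^c\psi)^j\wedge(dd^c\psi')^{N-1-j}.
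$$
The products are those of Bedford and Taylor, and they are probability
measures. Products of this kind put no mass on nowhere dense analytic sets
\cite{B-T}. We recall the standard properties of ${\mathcal E}$ (see
\cite{BBGZ}, sections 2 and 6).

\begin{properties}\label{energy}\
\begin{enumerate}
\item[i)] ${\mathcal E}(\psi,\psi')+{\mathcal E}(\psi',\psi'')=
{\mathcal E}(\psi,\psi'')$.
\item[ii)] $N\inf(\psi-\psi')\leq{\mathcal E}(\psi,\psi')\leq
N\sup(\psi-\psi')$.
\item[iii)] Let $\Psi$ be continuous and plurisubharmonic on
$\Delta\times(V\setminus\{0\})$, and assume that each
$\Psi_t=\Psi(t,\cdot)$ is a weight. Then, as currents on $\Delta$,
$$
dd^c\,{\mathcal E}(\Psi_t,\psi')=pr_{1*}\big((dd^c\Psi)^N\big),
$$
where $pr_1:\Delta\times\P(V)\to\Delta$ is the projection.
\end{enumerate}
\end{properties}

A basis $\bs=(s_1,\ldots,s_N)$ of $V$ defines the weight
$\psi_\bs(\sum a_is_i)=\log\sum|a_i|^2$.

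\begin{lemma}\label{det}
For $g\in{\rm GL}(V)$ one has
${\mathcal E}(\psi_\bs,\psi_{g\bs})=\log|\det g|^2$. Hence for each weight
$\psi$ the formula
\begin{equation}\label{norm}
\log|s_1\wedge\cdots\wedge s_N|^2={\mathcal E}(\psi,\psi_\bs)
\end{equation}
defines a norm on $\det V$.
\end{lemma}

\begin{proof}
The functional ${\mathcal E}$ is invariant under ${\rm GL}(V)$. So by
\ref{energy}, i) and ii), the map
$g\mapsto{\mathcal E}(\psi_\bs,\psi_{g\bs})$ is a continuous homomorphism to
$\R$. It is therefore a multiple of $\log|\det g|^2$, and scalar matrices
show that the factor is $1$. The second assertion follows from
\ref{energy},~i).
\end{proof}

\begin{proof}[Proof of \ref{metric}]
By \ref{psh}, applied to a constant family, $\nu\log\int_F|s|^{2/\nu}$ is a
weight on $H^0(F,\omega_F^\nu)$. We take the norm (\ref{norm}). It varies
continuously in families by \ref{energy}, ii).

For a family over $\Delta$, choose the basis $\bs$ in \ref{not2} such that
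$\eta=s_1\wedge\cdots\wedge s_N$. For the function $\Psi$ of \ref{psh} one
has
$$
{\mathcal E}(\Psi_t,\psi_\bs)=\log|\eta|^2-N\nu n(n+1)\log(1-|t|^2).
$$
By (\ref{levi}), on the image of $\sU$ in $\Delta\times\P^{N-1}$ we can write
$$
dd^c\Psi=\alpha+\nu\big(n(n+1)\rho-q_1\big)\,dd^c|t|^2 ,
$$
where $\alpha$ is the form given by $\nu\|(D_we)^\perp\|^2/\|e\|^2$. The
restriction of $\alpha$ to a fibre is $dd^c\psi_t$. By \ref{horizontal} it
has a non-trivial kernel at each point, so $\alpha^N=0$. Hence
$$
(dd^c\Psi)^N=N\nu\big(n(n+1)\rho-q_1\big)\,dd^c|t|^2\wedge\alpha^{N-1}.
$$
The complement of the image of $\sU$ carries no mass, neither for
$(dd^c\Psi)^N$ nor for the measures $(dd^c\psi_t)^{N-1}$ on the fibres. So
\ref{energy}, iii), yields
$$
-\lap\log|\eta|^2=N\nu\int_{\P^{N-1}}q_1(t,\cdot)\,(dd^c\psi_t)^{N-1}.
$$
The measure has total mass one, and $0\leq q_1\leq n(n+1)\rho$ by
\ref{schwarz}.
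\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pluricanonical forms near the boundary}

We return to the notations of \ref{not1}, and we write $N$ for the rank of
$f_*\omega^{[\nu]}$. For \ref{lip} we use forms whose integrals remain
bounded at the boundary. For \ref{height} we use forms whose integrals
diverge.

\begin{lemma}\label{bounded}
Let $g:X\to Y$ be a stable family over a projective variety, with a smooth
general fibre. Assume that $\omega_{X/Y}^{[m]}$ is invertible, and let $s$ be
a global section which vanishes at all points where $g$ is not smooth. Then
$\int_{X_y}|s|^{2/m}$ is bounded on the set of all $y$ with $X_y$ smooth.
\end{lemma}

\begin{proof}
By continuity it suffices to find a bound on a dense open set, and we may
replace $Y$ by an alteration. We use the semi-stable reduction theorem of
K. Adiprasito, G. Liu and M. Temkin \cite{ALT}, which refines \cite{A-K}. It
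allows us to assume that $Y$ is smooth, and that there is a birational
morphism $\pi:X'\to X$ from a projective manifold such that $g'=g\circ\pi$ is
locally given by
$$
y_i=\prod_{j\in J_i}x_j,\qquad i=1,\ldots,\dim Y,
$$
with disjoint non-empty sets $J_i$.

Write $K_{X'/Y}=\pi^*K_{X/Y}+\sum a_EE$. If $E$ dominates $Y$, then
$a_E\geq 0$ since the general fibre of $g$ is smooth. Otherwise $E$ maps onto
a divisor $B$. By stability $(X,g^*B)$ is log canonical over the general
point of $B$, and again $a_E\geq 0$. So $s$ pulls back to a regular section
$s'$ of $\omega_{X'/Y}^m$.

The section $s'$ vanishes at each point $\xi$ where $g'$ is not smooth. This
is clear if $g$ is not smooth at $\pi(\xi)$. Otherwise $X$ is smooth at
$\pi(\xi)$ and $\pi$ is not a local isomorphism at $\xi$, so the Jacobian of
$\pi$ vanishes there.

Cover $X'$ by finitely many unit polydiscs, with coordinates as above defined
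near their closures. Consider a fibre with all $y_i\neq 0$. Divide its part
in a polydisc into finitely many regions, according to the indices
$j(i)\in J_i$ for which $|x_j|$ is smallest. Let $J$ be the union of the sets
$J_i\setminus\{j(i)\}$. On such a region the $x_{j(i)}$ are determined by the
other coordinates, and the local generator of $\omega_{X'/Y}$ restricts to
$$
\Omega=\pm\bigwedge_{j\in J}\frac{dx_j}{x_j}\wedge
\bigwedge_{j\notin\bigcup J_i}dx_j .
$$
Write $s'=a\,\Omega^m$. For $j\in J_i\setminus\{j(i)\}$ the function $a$
vanishes on $x_j=x_{j(i)}=0$, hence $|a|\leq C|x_j|$ on the region. With
$\epsilon=1/\dim X'$ we obtain $|a|\leq C\prod_{j\in J}|x_j|^\epsilon$. So the
integral over the region is at most a constant times the integral of
$\prod_{j\in J}|x_j|^{2\epsilon/m-2}$ over a unit polydisc. The latter is
finite and independent of $y$.
\end{proof}

\begin{proof}[Proof of \ref{lip}]
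As in \cite{V-Z}, section 4, we embed the determinant in a tensor power. Let
$\sX^N\to\bsM$ be the $N$-fold fibre product of the universal family. It is
again a stable family \cite{BHPS}. Denote by ${\mathcal L}$ the $\nu$-th
reflexive power of its relative dualizing sheaf, and by $\Sigma$ its
non-smooth locus. For a local basis $\bs$ of $f_*\omega^{[\nu]}$ the
expression
$$
\delta(p_1,\ldots,p_N)=\det\big(s_i(p_j)\big)\otimes
(s_1\wedge\cdots\wedge s_N)^{-1}
$$
is independent of $\bs$. It defines a global section of
${\mathcal L}\otimes\lambda^{-1}$.

Fix $x_0=[F]\in\bM$. As $F$ is reduced, there is a smooth point $p$ of $F^N$
with $\delta(p)\neq 0$. The sheaf ${\mathcal L}$ is relatively ample and
$\lambda$ is ample. So for suitable $a,b>0$ the sheaf
${\mathcal L}^a\otimes\lambda^b$ descends to an ample sheaf on the coarse
space of $\sX^N$, and it has a section $\tau$ which vanishes on $\Sigma$ but
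not at $p$. Put
$$
s=\tau\,\delta^{b+k}\in H^0(\sX^N,{\mathcal L}^{a+b+k}\otimes\lambda^{-k})
\quad\mbox{and}\quad m=\nu(a+b+k).
$$
The products $s\sigma_i$ are relative $m$-canonical forms. For
$x=[F_x]\in M_h$ define
$$
I(x)=\max_i\int_{F_x^N}|s\sigma_i|^{2/m}.
$$
The stack $\bsM$ is covered by finitely many projective varieties whose
general points map to $\sM_h$ (see \cite{Kol1}). Hence $I$ is bounded above
on $M_h$, by \ref{bounded}. Some $s\sigma_i$ is non-zero at the smooth point
$p$, so $I$ has a positive lower bound near $x_0$.

\begin{claim}\label{characteristic}
There is a constant $C$ such that all moduli discs satisfy
$$
\frac{1}{2\pi}\int_0^{2\pi}
u_\gamma\big({\textstyle\frac12}e^{\sqrt{-1}\vartheta}\big)\,d\vartheta
-u_\gamma(0)\leq C .
$$
\end{claim}

\begin{proof}
Since $\bM$ is compact, we may assume that $\gamma(0)$ lies in a neighborhood
of $x_0$ on which $I$ has a positive lower bound. Let $X\to\Delta$ be the
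family inducing $\gamma$. Then $s\eta^k$ is an $m$-canonical form on its
$N$-fold product, and
$$
\log\max_i|c_i(t)|^2=m\log I(\gamma(t))-m\log\int_{X_t^N}|s\eta^k|^{2/m}.
$$
The left hand side differs from $u_\gamma$ by at most $\log(\ell+1)$. For the
first term on the right, the mean value over $|t|=\frac12$ exceeds the value
at $0$ at most by a constant, because of the two bounds for $I$. For the
second term, taken with its sign, the same follows from \ref{psh}, applied to
the product family with $(nN,m)$ in place of $(n,\nu)$.
\end{proof}

The left hand side in \ref{characteristic} is the value at $0$ of the Green
potential of the Riesz measure of $u_\gamma$ on $\{|t|<\frac12\}$. Let $H$ be
the harmonic function on $\{|t|<\frac14\}$ with the same boundary values as
$u_\gamma$. Then $H-u_\gamma$ is the Green potential on this smaller disc.
For $|t_1|<\frac14$ the smaller disc is contained in
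$\{|t-t_1|<\frac12|1-\bar t_1t|\}$. Green functions increase with the domain,
and \ref{characteristic} also applies to the composite of $\gamma$ with an
automorphism of $\Delta$ sending $0$ to $t_1$. Hence
$$
0\leq H-u_\gamma\leq C\quad\mbox{on }\{|t|<{\textstyle\frac14}\}.
$$
Write $H=\log|g|^2$ with $g$ holomorphic. The map
$c'=(c_0,\ldots,c_\ell)/g$ satisfies $e^{-C}\leq|c'|^2\leq 1$, and Cauchy's
estimate gives
$$
\lap u_\gamma(0)\leq\frac{|\partial_tc'(0)|^2}{|c'(0)|^2}\leq 16\,e^C .
$$
Using the automorphisms of $\Delta$ once more, we obtain \ref{lip}.
\end{proof}

\begin{proof}[Proof of \ref{height}]
Using the norm of \ref{metric} on $\lambda$, consider the continuous function
$$
\beta_0=\log\sum_{i=0}^\ell|\sigma_i|^2
$$
on $M_h$. For a moduli disc one has
$\beta_0\circ\gamma=u_\gamma+k\log|\eta|^2$. Since $u_\gamma$ is subharmonic,
\ref{lip} and \ref{metric} show that $\beta_0$ satisfies i). It remains to
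see that $\beta_0$ is bounded below and satisfies ii). Then
$\beta=\beta_0-\inf\beta_0+1$ is the function asked for.

Let $x_j\in M_h$ converge to $[F]\in\bM$. In a chart $W$ at $[F]$ choose
lifts $w_j\to w_0$ and a basis $\bs$ of $f_*\omega^{[\nu]}$. For
$a\in\C^N\setminus\{0\}$ put
$$
\psi_w(a)=\nu\log\int_{(X_w)_{\rm reg}}\Big|\sum_i a_is_i\Big|^{2/\nu}
\ \in\ (-\infty,\infty].
$$
The $\sigma_i$ have no common zero, so (\ref{norm}) gives
$$
\beta_0(x_j)=k\,{\mathcal E}(\psi_{w_j},\psi_\bs)+O(1).
$$
Near each smooth point of $F$ the family is a product. Exhausting
$F_{\rm reg}$ by compact sets, one sees that $\psi_w(a)$ is lower
semi-continuous in $(w,a)$. Hence there is a constant $A$ with
$\psi_{w_j}(a)\geq-A$ for all $j$ and all unit vectors $a$. By \ref{energy},
ii), the sequence $\beta_0(x_j)$ is bounded below. As $\bM$ is compact,
$\beta_0$ is bounded below on $M_h$.

Assume now that $F$ is not normal or not log terminal. In the first case $F$
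has double points in codimension one, and a local generator of
$\omega_F^{[\nu]}$ has a pole of order $\nu$ along the double locus on each
branch. In the second case it has a pole of order at least $\nu$ along some
divisor on a desingularization. Since $\omega_F^{[\nu]}$ is globally
generated, in both cases $\psi_{w_0}(a)=\infty$ for some $a$. The sections
with a finite integral form a linear subspace. After a linear change of $\bs$
we may assume that this subspace lies in $\{a_1=0\}$.

\begin{claim}\label{blowup}
Given $R>0$, one has for all large $j$ and all $a\neq 0$
$$
\psi_{w_j}(a)\geq\log\big(R|a_1|^2+|a|^2\big)-A-1 .
$$
\end{claim}

\begin{proof}
Otherwise, along a subsequence, the inequality fails for unit vectors
$a^{(j)}$ converging to some $a$. If $a_1\neq 0$, the left hand side tends to
infinity by semi-continuity, whereas the right hand side is bounded. If
$a_1=0$, the right hand side tends to $-A-1$, whereas the left hand side is
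at least $-A$. Both cases are impossible.
\end{proof}

By \ref{det}, the weight $\psi'=\log(R|a_1|^2+|a|^2)$ satisfies
${\mathcal E}(\psi',\psi_\bs)=\log(R+1)$. So \ref{blowup} and \ref{energy}
give
$$
\liminf_{j\to\infty}{\mathcal E}(\psi_{w_j},\psi_\bs)\geq
\log(R+1)-N(A+1).
$$
Since $R$ is arbitrary, $\beta_0(x_j)$ tends to infinity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}
\bibitem{A-K} Abramovich, D., Karu, K.: Weak semistable reduction in
characteristic 0. Invent. Math. {\bf 139} (2000).
\bibitem{ALT} Adiprasito, K., Liu, G., Temkin, M.: Semistable reduction in
characteristic 0. S\'em. Lothar. Combin. {\bf 82B}; arXiv:1810.03131.
\bibitem{B-T} Bedford, E., Taylor, B. A.: A new capacity for plurisubharmonic
functions. Acta Math. {\bf 149} (1982).
\bibitem{BBGZ} Berman, R., Boucksom, S., Guedj, V., Zeriahi, A.: A
variational approach to complex Monge-Amp\`ere equations. Publ. Math. IH\'ES
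{\bf 117} (2013).
\bibitem{B-P} Berndtsson, B., P\u{a}un, M.: Bergman kernels and the
pseudoeffectivity of relative canonical bundles. Duke Math. J. {\bf 145}
(2008).
\bibitem{BPW} Berndtsson, B., P\u{a}un, M., Wang, X.: Algebraic fiber spaces
and curvature of higher direct images. J. Inst. Math. Jussieu {\bf 21}
(2022).
\bibitem{BHPS} Bhatt, B., Ho, W., Patakfalvi, Zs., Schnell, C.: Moduli of
products of stable varieties. Compos. Math. {\bf 149} (2013).
\bibitem{C-O} Campbell, L. A., Ogawa, R. H.: On preserving the Kobayashi
pseudodistance. Nagoya Math. J. {\bf 57} (1975).
\bibitem{Den} Deng, Y.: On the hyperbolicity of base spaces for maximally
variational families of smooth projective varieties (with an appendix by
D. Abramovich). J. Eur. Math. Soc. {\bf 24} (2022).
\bibitem{DLSZ} Deng, Y., Lu, S., Sun, R., Zuo, K.: Picard theorems for moduli
spaces of polarized varieties. arXiv:1911.02973.
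\bibitem{FLW} Feng, H., Liu, K., Wan, X.: Chern forms of holomorphic Finsler
vector bundles and some applications. Internat. J. Math. {\bf 27} (2016).
\bibitem{Fuj} Fujino, O.: Semipositivity theorems for moduli problems. Ann.
of Math. {\bf 187} (2018).
\bibitem{Gri} Griffiths, P. (ed.): Topics in transcendental algebraic
geometry. Ann. of Math. Stud. {\bf 106}, Princeton (1984).
\bibitem{Kob} Kobayashi, S.: Complex Finsler vector bundles. Contemp. Math.
{\bf 196} (1996).
\bibitem{Kol1} Koll\'ar, J.: Projectivity of complete moduli. J. Differential
Geom. {\bf 32} (1990).
\bibitem{Kol2} Koll\'ar, J.: Families of varieties of general type. Cambridge
Tracts in Math. {\bf 231} (2023).
\bibitem{K-M} Koll\'ar, J., Mori, S.: Birational geometry of algebraic
varieties. Cambridge Tracts in Math. {\bf 134} (1998).
\bibitem{Loo} Looijenga, E.: Isolated singular points on complete
intersections. London Math. Soc. Lecture Note Ser. {\bf 77} (1984).
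\bibitem{MB} Moret-Bailly, L.: Un th\'eor\`eme de puret\'e pour les familles
de courbes lisses. C. R. Acad. Sci. Paris {\bf 300} (1985).
\bibitem{Mum} Mumford, D.: Some footnotes to the work of C. P. Ramanujam. In:
C. P. Ramanujam, a tribute. Springer (1978).
\bibitem{PTW} Popa, M., Taji, B., Wu, L.: Brody hyperbolicity of base spaces
of certain families of varieties. Algebra Number Theory {\bf 13} (2019).
\bibitem{Roy} Royden, H. L.: Automorphisms and isometries of Teichm\"uller
space. Ann. of Math. Stud. {\bf 66}, Princeton (1971).
\bibitem{Sch} Schumacher, G.: Positivity of relative canonical bundles and
applications. Invent. Math. {\bf 190} (2012); see also arXiv:1702.07628.
\bibitem{Tak} Takayama, S.: On moderate degenerations of polarized Ricci-flat
K\"ahler manifolds. J. Math. Sci. Univ. Tokyo {\bf 22} (2015).
\bibitem{T-Y} To, W.-K., Yeung, S.-K.: Finsler metrics and Kobayashi
hyperbolicity of the moduli spaces of canonically polarized manifolds. Ann.
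of Math. {\bf 181} (2015).
\bibitem{Tos} Tosatti, V.: Families of Calabi-Yau manifolds and canonical
singularities. Int. Math. Res. Not. (2015).
\bibitem{Vie} Viehweg, E.: Quasi-projective moduli for polarized manifolds.
Ergebnisse der Mathematik (3) {\bf 30}, Springer (1995).
\bibitem{V-Z} Viehweg, E., Zuo, K.: On the Brody hyperbolicity of moduli
spaces for canonically polarized manifolds. Duke Math. J. {\bf 118} (2003).
\bibitem{Wan} Wang, C.-L.: On the incompleteness of the Weil-Petersson metric
along degenerations of Calabi-Yau manifolds. Math. Res. Lett. {\bf 4} (1997).
\end{thebibliography}
\end{document}
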